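\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbf{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bpsi}{\overline{\psi}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\title{On the characteristic polynomials of Gaussian and sparse random band matrices in arbitrary dimension}
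\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
We study the correlation functions of characteristic polynomials of hermitian random band matrices on a $d$-dimensional torus of side $L$, with an even number $w$ of orbitals per site and variance profile $w^{-1}(1-W^2\Delta)^{-1}$. Let $g_d(L)$ be $L$, $\log L$ and $1$ for $d=1$, $d=2$ and $d\ge3$. We prove that at the centre of the spectrum the correlation functions of every even order converge to those of GUE if $wW^2\gg g_d(L)$, and factorize if $wW^2\ll g_d(L)$. These are the thresholds conjectured for the Anderson transition of band matrices. For $d\ge3$ the GUE form is obtained even at a \emph{fixed} large band width, for almost every member of a family of arbitrarily small perturbations of the profile. For diluted band matrices of finite mean degree $p$ the second correlation function has an additional threshold at $p=2$. Nonzero energies are treated for the second correlation function after a weak correlated potential is added to the matrix.
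\end{abstract}

\section{Introduction and main results}

Let $\T=(\mathbb{Z}/L\mathbb{Z})^d$ with an even $L\ge4$, and let $N=L^d$. Each site of $\T$ carries $w$ orbitals. The orbitals are numbered by $j=1,\ldots,n$, where $n=wN$, and $u(j)$ is the site of the orbital $j$. Take a function $K:\T\to[0,\infty)$ which is even in each coordinate and positive on the unit vectors, and put
\begin{equation}\label{profile}
(\cL f)(u)=\sum_{v\in\T}K(u-v)(f(u)-f(v)),\qquad J=(I+\cL)^{-1},\qquad S_{jk}=\frac{J_{u(j)u(k)}}{w}.
\end{equation}
The matrix $S$ is symmetric, its entries are positive and its row sums equal one. The main example is $\cL=-W^2\Delta$, where $\Delta$ is the lattice Laplacian. In this case $J_{uv}$ decays exponentially on the scale $W$.

We deal with the hermitian $n\times n$ matrices $M$ with entries
\begin{equation}\label{ensemble}
M_{jk}=\sqrt{\nu_{jk}/p}\;g_{jk}\quad(j<k),\qquad M_{jj}=\sqrt{2\nu_{jj}/p}\;g_{jj}.
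\end{equation}
Here $g_{jk}$ are standard complex and $g_{jj}$ standard real Gaussian variables, $\nu_{jk}$ and $\nu_{jj}$ are Poisson variables with means $pS_{jk}$ and $pS_{jj}/2$, and all these variables are independent. Thus $\E|M_{jk}|^2=S_{jk}$, and a row contains on average at most $p$ nonzero entries. We allow $p=\infty$, which means $M_{jk}=\sqrt{S_{jk}}\,g_{jk}$. This is the Gaussian band matrix in the orbital form of Wegner \cite{We}.

Band matrices are a standard model of the Anderson transition. For $\cL=-W^2\Delta$ the local statistics in the bulk are expected to be those of GUE if $wW^2\gg g_d(L)$ and Poisson if $wW^2\ll g_d(L)$, where
\begin{equation}\label{gd}
g_1(L)=L,\qquad g_2(L)=\log L,\qquad g_d(L)=1\quad(d\ge3);
\end{equation}
see \cite{FM} for $d=1$ and the surveys \cite{Sp,Bo}. In particular, for $d\ge3$ a fixed large band width should suffice for GUE behaviour in an arbitrarily large volume. The GUE side has been proved for $d=1$ in \cite{YY}, and for $d\ge2$ in \cite{DYYY2,DYYY3} when the width is at least a power $L^\varepsilon$. At fixed width in $d=3$, the density of states was analysed in \cite{DPS}, and an ordered phase was established for a simplified sigma model in \cite{DSZ}. On random regular graphs bulk universality is now known \cite{HHW}, but their geometry is that of a tree.

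The same transition is expected in the correlation functions of characteristic polynomials. For $d=1$ this is a theorem for the second correlation function, at bulk energies and with $w=1$. The GUE side is due to T.~Shcherbina \cite{Sh14}, the factorization to M.~and T.~Shcherbina \cite{ShSh}, and the crossover is described in \cite{Sh20}. These proofs rely on the one-dimensional structure. In any dimension, the sigma-model approximation to the second correlation function is the classical Heisenberg model (see \cite{Sp}), which is ordered for $d\ge3$ by \cite{FSS}. However, we know of no result which locates the transition for the matrices themselves when $d\ge2$. That is the problem addressed here.

Our starting point is the paper of Afanasiev \cite{Af} on sparse mean-field matrices, which develops the method of \cite{Sh11} (see \cite{AS} for a non-hermitian version). It represents a product of $2m$ determinants as an integral over hermitian operators on \emph{all} the exterior powers $\Lambda^l\mathbb{C}^{2m}$, $l=1,\ldots,2m$. We attach such a collection of operators to every site of $\T$. At the centre of the spectrum the result is a ferromagnetic spin system with a positive weight, and the infrared bound of \cite{FSS,FILS} applies to it. Infrared bounds were used for averaged fermionic determinants earlier, in lattice gauge theory, by Salmhofer and Seiler \cite{SS}. The spin system has several competing families of ground states, and only one of them gives the GUE answer. We exclude the others by using that the correlation function is a positive definite kernel. No expansion around a saddle point is needed.

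For real $\lambda$ and $X=\diag\{x_1,\ldots,x_{2m}\}$ with real $x_a$ define
\begin{equation}\label{FD}
F_{2m}(\Lambda)=\E\prod_{a=1}^{2m}\det(\lambda_a-M),\qquad
D_{2m}(X)=\frac{F_{2m}(\lambda I+X/n)}{F_{2m}(\lambda I)},
\end{equation}
where $\Lambda=\diag\{\lambda_a\}$. For GUE and $\lambda=0$ the limit of $D_{2m}$ is (see \cite{BH})
\begin{equation}\label{GUE}
\cS_{2m}(X)=\int_{U(2m)}e^{-i\tr XU\diag\{I_m,-I_m\}U^*}dU
=C_m\frac{\det\Big\{\dfrac{\sin(x_j-x_{m+k})}{x_j-x_{m+k}}\Big\}_{j,k=1}^m}{\prod\limits_{1\le j<k\le m}(x_j-x_k)(x_{m+j}-x_{m+k})},
\end{equation}
where $dU$ is the Haar probability measure and $C_m$ is fixed by $\cS_{2m}(0)=1$. In particular, $\cS_2(X)=\sin(x_1-x_2)/(x_1-x_2)$.

The geometry enters through the effective resistance $\cR(u,v)$ of the network with conductances $wK$:
\begin{equation}\label{resistance}
\cR(u,v)^{-1}=\min\{w(\theta,\cL\theta):\ \theta\in\R^\T,\ \theta_v-\theta_u=1\},\qquad \cR(u,u)=0.
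\end{equation}
Let $\hat\cL(k)$, $k\in\frac{2\pi}{L}\T$, be the eigenvalues of $\cL$, and put
\begin{equation}\label{Gamma}
\Gamma=\frac1n\sum_{k\ne0}\frac1{\hat\cL(k)}=\frac1{2N}\sum_v\cR(0,v),\qquad
\gamma=\frac1N\sum_v\min\{1,\cR(0,v)^{-1}\}.
\end{equation}
So $\Gamma\to0$ says that a typical resistance is small, and $\gamma\to0$ says that it is large.

We call $\cL$ \emph{reflection positive} if the following holds. For every reflection $\vartheta$ of $\T$ in a coordinate hyperplane bisecting edges, which exchanges two halves $\T_\pm$ of the torus, the matrix $\{K(u-\vartheta v)\}_{u,v\in\T_+}$ is positive semidefinite. This is true for $-\Delta$, for
\begin{equation}\label{Gl}
I-G_\ell,\qquad G_\ell=(I-\ell^2\Delta)^{-1},\quad \ell>0,
\end{equation}
and for their combinations with nonnegative coefficients (Section \ref{sec:IR}).

In Theorems \ref{th1} and \ref{th2} we take any sequence of ensembles with $n\to\infty$. The parameters $L$, $w$ and $K$ may vary along it.

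\begin{theorem}\label{th1}
Let $M$ be given by \eqref{profile}--\eqref{ensemble} with $w$ even, and let $\lambda=0$ and $m\ge1$.
\begin{enumerate}[(i)]
\item If $\cL$ is reflection positive, $\Gamma\to0$, and $p\to\infty$ or $p=\infty$, then $D_{2m}(X)\to\cS_{2m}(X)$.
\item If $\gamma\to0$ and $p$ is bounded away from zero, then $D_{2m}(X)\to1$.
\end{enumerate}
For $\cL=-W^2\Delta$, fixed $d$ and $L\to\infty$, we have $\Gamma\to0$ if $wW^2/g_d(L)\to\infty$, and $\gamma\to0$ if $wW^2/g_d(L)\to0$.
\end{theorem}

\emph{Remarks}
\begin{enumerate}
\item For $d=2$ the GUE form persists up to $L=\exp\{o(wW^2)\}$, and this scale is optimal. For $d\ge3$ the width may grow arbitrarily slowly, so one may also let $L\to\infty$ first and $wW^2\to\infty$ afterwards. For $m\ge2$ the statement seems to be new even when $d=1$.

\item The theorem also covers $\cL=W^\alpha(-\Delta)^{\alpha/2}$, $0<\alpha<2$, whose profile decays as $|u-v|^{-d-\alpha}$. For $d=1$ a typical resistance is $(wW^\alpha)^{-1}$ times $1$, $\log L$ or $L^{\alpha-1}$, according as $\alpha<1$, $\alpha=1$ or $\alpha>1$. This agrees with the critical decay $|u-v|^{-2}$ predicted in \cite{MFDQS}.

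\item The theorem concerns characteristic polynomials. It does not prove the conjecture on the eigenvalue statistics. The restrictions to $\lambda=0$ and to even $w$ make the weight in Proposition \ref{pr1} positive, and we are not able to remove them for the matrix $M$ itself.
\end{enumerate}

The next result deals with finite $p$ and with other energies. Let $(V_u)_{u\in\T}$ be a centred Gaussian field, independent of $M$, with
\begin{equation}\label{V}
\E V_uV_v=J_{uv}/(2w),\qquad\text{and let}\quad V=\diag\{V_{u(j)}\}_{j=1}^n.
\end{equation}
The variance of $V_u$ is half that of a single diagonal entry of $M$.

\begin{theorem}\label{th2}
Let $m=1$, fix $p\in(0,\infty]$ and $\lambda\in\R$, and put $r=\sqrt{\max\{0,\,1-\lambda^2-2/p\}}$. Assume one of the following:
\begin{enumerate}[(a)]
\item $\lambda=0$ and $w$ is even;
\item $M$ is replaced by $M+V$ in \eqref{FD}, $x_1+x_2=0$, and either $w$ is even or $p=\infty$.
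\end{enumerate}
If $\cL$ is reflection positive and $\Gamma\to0$, then
\begin{equation*}
D_2(X)\to\frac{\sin r(x_1-x_2)}{r(x_1-x_2)},
\end{equation*}
where the right side is $1$ for $r=0$. If $\gamma\to0$, then $D_2(X)\to1$.
\end{theorem}

\emph{Remarks}
\begin{enumerate}
\item In case (a) the mean-field threshold $p=2$ of \cite{Af} survives on the lattice when the resistances are small. When they are large, $D_2$ factorizes for every $p$.

\item The limit in case (b) is the mean-field limit of \cite{Af} at the energy $2\lambda$. Informally, the weight $\det^2$ moves the spatial mean of $V$ to $-\lambda$. For $p=\infty$ this case includes $w=1$.
\end{enumerate}

Finally, we keep the band width fixed. Let $\varepsilon_1,\varepsilon_2,\ldots$ be any summable sequence of positive numbers; they may be as small, and may decrease as fast, as one wishes. For $c=(c_0,c_1,\ldots)$ with $c_\ell\in[0,1]$ put
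\begin{equation}\label{Lc}
\cL_c=-(1+c_0)W^2\Delta+\sum_{\ell=1}^\infty\varepsilon_\ell c_\ell\,(I-G_\ell).
\end{equation}

\begin{theorem}\label{th3}
Let $d\ge3$, $m\ge1$, $\delta\in(0,1)$, $p=\infty$ and $\lambda=0$. There is $C_0=C_0(d,m,\delta)$ with the following property. Fix an even $w$ and $W$ with $wW^2\ge C_0$, and let $\cL=\cL_c$. Then for almost every $c$ (with respect to the product of Lebesgue measures) there are numbers $r_L\in[1-\delta,1+\delta]$ such that for all $X$
\begin{equation*}
\lim_{L\to\infty}\big(D_{2m}(X)-\cS_{2m}(r_LX)\big)=0.
\end{equation*}
\end{theorem}

\emph{Remarks}
\begin{enumerate}
\item The factor $r_L$ only fixes the unit of length on the spectral axis. Thus the exact GUE form appears in the infinite-volume limit of a fixed lattice model. By Theorem \ref{th1}(ii), for $\cL=-W^2\Delta$ and $d\le2$ the limit at any fixed width is $1$.

\item The use of generic parameters to obtain concentration is borrowed from the theory of spin glasses \cite{GG}. For the single profile $\cL=-W^2\Delta$ at fixed width we obtain only the approximate statement contained in Theorem \ref{th1}(i).
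\end{enumerate}

Section \ref{sec:repr} derives the spin representation. Theorems \ref{th1}, \ref{th2} and \ref{th3} are proved in Sections \ref{sec:th1}, \ref{sec:th2} and \ref{sec:th3}. The Appendix states the standard tools. Unless otherwise stated, $C$ stands for positive constants depending only on $m$, $\lambda$ and a lower bound for $p$.

\section{Integral representation}\label{sec:repr}

We use the following notation.
\begin{itemize}
\item $\mathcal I_l$ is the set of increasing $l$-tuples $\alpha=(\alpha_1,\ldots,\alpha_l)$ in $\{1,\ldots,2m\}$. It labels the standard basis of $\Lambda^l\mathbb{C}^{2m}$.
\item $\cH$ is the real space of collections $Y=(Q_1,\ldots,Q_{2m})$, where $Q_l$ is a hermitian operator on $\Lambda^l\mathbb{C}^{2m}$. Its scalar product is $(Y,Y')=\sum_l\tr Q_lQ_l'$. The group $U(2m)$ acts on $\cH$ orthogonally, by $Q_l\mapsto U^{\wedge l}Q_l(U^{\wedge l})^*$.
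\item $b_l=\sqrt{l!\,p^{1-l}}$. For $p=\infty$ this means $b_1=1$ and $b_l=0$, $l\ge2$.
\item For Grassmann variables $\bpsi_a,\psi_a$, $a=1,\ldots,2m$, and $\alpha,\beta\in\mathcal I_l$ let $\pi_{\alpha\beta}=\prod_{q=1}^l\bpsi_{\alpha_q}\psi_{\beta_q}$. Following \cite{Af}, define the polynomial
\begin{equation}\label{A}
A(Y)=\int\exp\bigg\{\sum_{l=1}^{2m}b_l\sum_{\alpha,\beta\in\mathcal I_l}(Q_l)_{\alpha\beta}\,\pi_{\alpha\beta}\bigg\}\,d\bpsi\,d\psi.
\end{equation}
It has degree $2m$, and $A(Y)=\det Q_1$ if $p=\infty$.
\item For a configuration $Y=(Y_u)_{u\in\T}\in\cH^\T$ and a matrix $B$ on $\T$ we write $(Y,BY)=\sum_{u,v}B_{uv}(Y_u,Y_v)$. A bar denotes the spatial mean: $\bar Y=N^{-1}\sum_uY_u$ and $\bar Q_1=N^{-1}\sum_uQ_{1,u}$.
\item $\E_0$ is the expectation for the Gaussian measure on $\cH^\T$ with density proportional to $\exp\{-\frac w2(Y,(I+\cL)Y)\}$.
\end{itemize}

\begin{proposition}\label{pr1}
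The polynomial $A$ is real on $\cH$ and invariant under $U(2m)$. Let $w$ be even, and let $\av{\cdot}$ be the expectation for the probability measure on $\cH^\T$ with density proportional to
\begin{equation}\label{measure}
\exp\Big\{-\frac w2(Y,\cL Y)-w\sum_u\Phi(Y_u)\Big\},\qquad \Phi(Y)=\frac{|Y|^2}2-\log|A(Y)|.
\end{equation}
Then for $\lambda=0$
\begin{equation}\label{repr}
D_{2m}(X)=e^{\tr X^2/2n}\av{e^{-i\tr X\bar Q_1}}.
\end{equation}
\end{proposition}

For $m=1$ the operator $Q_2$ is a real number $s$. Write $Q_1=tI+Q^0$ with $\tr Q^0=0$, and let $\pm\rho$, $\rho\ge0$, be the eigenvalues of $Q^0$. Then
\begin{equation}\label{A2}
A(Y)=t^2-\rho^2+b_2s,\qquad \frac{|Y|^2}2=t^2+\rho^2+\frac{s^2}2,\qquad b_2^2=\frac2p.
\end{equation}

\begin{proposition}\label{pr2}
In case (b) of Theorem \ref{th2}, formula \eqref{repr} holds for every real $\lambda$, provided that $\cH$ is replaced by its subspace $\{t=0\}$ and $A$ by
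\begin{equation}\label{Alambda}
A_\lambda(Y)=\lambda^2-\det Q^0-b_2s=\lambda^2+\rho^2-b_2s.
\end{equation}
\end{proposition}

\subsection{Proof of Proposition \ref{pr1}}

The antilinear map which exchanges $\bpsi_a$ with $\psi_a$ and reverses the order of factors sends $\pi_{\alpha\beta}$ to $\pi_{\beta\alpha}$. It therefore fixes both the exponent in \eqref{A} and the monomial $\prod_a\bpsi_a\psi_a$. Hence $A$ is real. The substitution $\bpsi\to\bpsi U$, $\psi\to U^*\psi$ preserves the integral and acts on $(\pi_{\alpha\beta})$ through $U^{\wedge l}$. This gives the invariance.

It is useful to let the spectral parameters depend on the site, $\Lambda_u=\diag\{\lambda_{u,a}\}_{a=1}^{2m}$. Take Grassmann variables $\bpsi_{ja},\psi_{ja}$ and put $\chi_{jk}=\sum_a\bpsi_{ja}\psi_{ka}$. By \eqref{det},
\begin{equation*}
\prod_{a}\det\big(\diag\{\lambda_{u(j),a}\}_{j}-M\big)=\int\exp\bigg\{\sum_{j,a}\lambda_{u(j),a}\bpsi_{ja}\psi_{ja}-\sum_{j,k}M_{jk}\chi_{jk}\bigg\}\,d\bpsi\,d\psi.
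\end{equation*}
Averaging over $g_{jk}$ produces $\exp\{\nu_{jk}\chi_{jk}\chi_{kj}/p\}$ for each $j\le k$. Averaging next over the Poisson variables, we get
\begin{equation}\label{averaged}
\E\exp\bigg\{-\sum_{j,k}M_{jk}\chi_{jk}\bigg\}=\exp\bigg\{\frac12\sum_{j,k}S_{jk}\sum_{l=1}^{2m}\frac{p^{1-l}}{l!}(\chi_{jk}\chi_{kj})^l\bigg\}.
\end{equation}
For $p=\infty$ the same formula holds, with the term $l=1$ only.

Let $\pi^j_{\alpha\beta}$ be $\pi_{\alpha\beta}$ formed from the variables with the index $j$. We have $\chi_{jk}^l=l!\sum_{\alpha\in\mathcal I_l}\prod_q\bpsi_{j\alpha_q}\psi_{k\alpha_q}$ and $\bpsi_{ja}\psi_{ka}\bpsi_{kb}\psi_{jb}=-\bpsi_{ja}\psi_{jb}\bpsi_{kb}\psi_{ka}$. Consequently, for all $j$ and $k$,
\begin{equation*}
\frac{p^{1-l}}{l!}(\chi_{jk}\chi_{kj})^l=(i^lb_l)^2\sum_{\alpha,\beta\in\mathcal I_l}\pi^j_{\alpha\beta}\pi^k_{\beta\alpha}.
\end{equation*}
Under $\E_0$ the fields with different $l$ are independent, and
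\begin{equation*}
\E_0\,(Q_{l,u(j)})_{\alpha\beta}(Q_{l,u(k)})_{\beta'\alpha'}=S_{jk}\,\delta_{\alpha\alpha'}\delta_{\beta\beta'}.
\end{equation*}
So, by \eqref{HS}, the right side of \eqref{averaged} equals
\begin{equation*}
\E_0\exp\bigg\{\sum_j\sum_li^lb_l\sum_{\alpha,\beta\in\mathcal I_l}(Q_{l,u(j)})_{\alpha\beta}\,\pi^j_{\alpha\beta}\bigg\}.
\end{equation*}
The Grassmann integral is now a product over $j$. Write $\lambda_{u,a}=i(-i\lambda_{u,a})$. Then each pair $\bpsi\psi$ carries one factor $i$, and the integral over the variables with the index $j$ is $i^{2m}A(Y_{u(j)}-i\Lambda_{u(j)})$. Here $-i\Lambda_u$ is added to the component $Q_1$. We have proved that, for any $w$,
\begin{equation}\label{dual}
\E\prod_{a}\det\big(\diag\{\lambda_{u(j),a}\}_j-M\big)=(-1)^{mn}\,\E_0\prod_uA(Y_u-i\Lambda_u)^w.
\end{equation}

Take $\Lambda_u=X/n$ and shift every $Q_{1,u}$ by $iX/n$. The shift is legitimate because the integrand is a polynomial times a Gaussian. Since $\cL$ annihilates constants, the Gaussian density is multiplied by $\exp\{-i\tr X\bar Q_1+\tr X^2/2n\}$. For even $w$ we have $A^w=|A|^w$, so $F_{2m}(0)>0$ and \eqref{repr} follows. $\blacksquare$

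\subsection{Proof of Proposition \ref{pr2}}

Condition on $V$ and apply \eqref{dual} with $\Lambda_u=(\lambda-V_u)I+X/n$. Since $\tr X=0$,
\begin{equation*}
-A(Y_u-i\Lambda_u)=-(t_u+iV_u-i\lambda)^2-\det(Q^0_u-iX/n)-b_2s_u.
\end{equation*}
Under $\E_0$ the field $t$ is independent of $Q^0$ and $s$ and has covariance $J/(2w)$, the same as $V$. Hence the law of the complex vector $t+iV$ is invariant under multiplication by $e^{i\varphi}$. The average of a polynomial in $t+iV$ is therefore its value at zero, and
\begin{equation*}
F_2(\lambda I+X/n)=\E_0\prod_uA_\lambda(Y_u-iX/n)^w.
\end{equation*}
We have $A_\lambda^w\ge0$ if $w$ is even or $b_2=0$. It remains to shift $Q_u^0$ by $iX/n$ as above. $\blacksquare$

\section{Proof of Theorem \ref{th1}}\label{sec:th1}

By \eqref{repr} we have to find the limiting law of $\bar Q_1$. The first three lemmas hold for the measure of Proposition \ref{pr1} and for that of Proposition \ref{pr2}, with the same proofs. In them $A$ stands for $A_\lambda$ in the second case, $D=\dim\cH$, and $g$ is a standard Gaussian vector in $\cH$. Note that both measures are invariant under translations of $\T$ and under the simultaneous action of $U(2m)$ at all sites.

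\begin{lemma}\label{lem:moment}
If $p$ is bounded away from zero, then $\av{|Y_u|^2}\le C$.
\end{lemma}

\emph{Proof.} Let $Z=\E_0\prod_u|A(Y_u)|^w$. We have $|A(Y)|\le Ce^{|Y|^2/8}$, and the covariance of $\E_0$ is at most $w^{-1}I$. Therefore
\begin{equation}\label{upper}
Z\av{\exp\Big\{\frac w8\sum_u|Y_u|^2\Big\}}\le C^n\,\E_0\exp\Big\{\frac w4\sum_u|Y_u|^2\Big\}\le C^n2^{DN/2}.
\end{equation}
Let $Y^0$ have $Q_1=\diag\{I_m,-I_m\}$ and all other components zero, so that $|A(Y^0)|\ge1$. Shift all $Y_u$ by $Y^0$ and use Jensen's inequality:
\begin{equation*}
Z\ge\exp\big\{-n|Y^0|^2/2+n\,\E\log|A(Y^0+\sigma g)|\big\},\qquad \sigma^2=J_{00}/w\le1.
\end{equation*}
As $\sigma$ and $p$ vary, the polynomials $g\mapsto A(Y^0+\sigma g)$ stay in a compact set which does not contain zero. By Section \ref{sec:CW}, $Z\ge e^{-Cn}$. Jensen's inequality applied to \eqref{upper} now gives the assertion. $\blacksquare$

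\medskip
In particular, the laws of $\bar Q_1$ are tight. By a \emph{limit law} we mean the weak limit of these laws along a subsequence, and $Q$ denotes a random matrix with this law. Every limit law is invariant under unitary conjugation.

\begin{lemma}\label{lem:order}
Let $\cL$ be reflection positive, $n\to\infty$, $\Gamma\to0$ and $p\to p_\infty\in(0,\infty]$. Let $\cM$ be the set of minimum points of $\Phi$ for $p=p_\infty$. Then $\dist(\bar Y,\cM)\to0$ in probability.
\end{lemma}

\emph{Proof.} Put $\Psi=\Phi-\min\Phi\ge0$. Write $Y_u=y+\phi_u$ with $y=\bar Y$ and $\sum_u\phi_u=0$. Let $\E'$ refer to the Gaussian law of $\phi$ with density proportional to $\exp\{-\frac w2(\phi,\cL\phi)\}$. By \eqref{Gamma}, each $\phi_u$ is distributed under $\E'$ as $\sqrt\Gamma g$. Define
\begin{equation*}
Z(\tau)=\int_\cH\E'\exp\Big\{-\tau w\sum_u\Psi(y+\phi_u)\Big\}dy.
\end{equation*}
The ratio $Z(1/2)/Z(1)$ is the expectation of $\exp\{\frac w2\sum_u\Psi(Y_u)\}$. So Jensen's inequality gives
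\begin{equation}\label{Jensen}
\av{\Psi(Y_u)}\le\frac2n\log\frac{Z(1/2)}{Z(1)}.
\end{equation}
Since $\Psi(Y)\ge\max\{0,|Y|^2/4-C\}$, we have $\sum_u\Psi(y+\phi_u)\ge N\max\{0,|y|^2/4-C\}$. Hence $Z(1/2)\le C$.

To bound $Z(1)$ from below, fix $Y^*\in\cM$ and $\delta>0$, keep only $|y-Y^*|\le\delta$, and apply Jensen's inequality to $\E'$:
\begin{equation*}
Z(1)\ge C^{-1}\delta^D\exp\Big\{-n\sup_{|y-Y^*|\le\delta}\E\,\Psi(y+\sqrt\Gamma g)\Big\}.
\end{equation*}
The function $e^{-\Phi}=|A|e^{-|Y|^2/2}$ depends continuously on $1/p$ in the uniform norm, so $\min\Phi$ is continuous in $1/p$. By Section \ref{sec:CW}, $\E\,\Psi(y+\sqrt\Gamma g)$ is then continuous in $(y,\Gamma,1/p)$ at the point $(Y^*,0,1/p_\infty)$, where it vanishes. Letting $n\to\infty$ and then $\delta\to0$ in \eqref{Jensen}, we obtain $\av{\Psi(Y_u)}\to0$. The uniform convergence of $e^{-\Phi}$ and its decay at infinity show that $\dist(Y_u,\cM)\to0$ in probability.

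Finally, Parseval's identity and the infrared bound \eqref{IR} give $\av{|Y_u-\bar Y|^2}\le D\Gamma\to0$. $\blacksquare$

\medskip
The next lemma is a form of Mermin's argument \cite{Me}.

\begin{lemma}\label{lem:MW}
If $\gamma\to0$ and $p$ is bounded away from zero, then under every limit law $Q$ is a multiple of the identity almost surely.
\end{lemma}

\emph{Proof.} Fix a hermitian $2m\times2m$ matrix $H$ with $\|H\|\le1$. Let $\cT$ be the generator of the action of $e^{i\tau H}$ on $\cH$. It is antisymmetric, $\|\cT\|\le C$, and $\cT Q_1=i[H,Q_1]$.

Fix $u\ne v$, and let $\theta$ be a minimizer in \eqref{resistance}. Denote by $\cD$ the derivative at $\tau=0$ along the flow $Y_z\mapsto e^{\tau\theta_z\cT}Y_z$, $z\in\T$. The flow preserves the Lebesgue measure and each $\Phi(Y_z)$. Hence, with $\cE=\frac w2(Y,\cL Y)$, we have $\av{\cD B}=\av{B\,\cD\cE}$ for every $B$ which is smooth along the flow and polynomially bounded together with $\cD B$. Taking $B=\cD\cE$ and using Lemma \ref{lem:moment}, we get
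\begin{equation*}
\av{(\cD\cE)^2}=\av{\cD^2\cE}=-\frac w2\sum_{z,z'}K(z-z')(\theta_z-\theta_{z'})^2\av{(Y_z,\cT^2Y_{z'})}\le Cw(\theta,\cL\theta)=\frac C{\cR(u,v)}.
\end{equation*}

For $a>0$ let $\kappa_z=Q_{1,z}\min\{1,a/|Q_{1,z}|\}$. This truncation commutes with the group action. For $B=(\cT\kappa_u,\kappa_v)$ we have $\cD B=(\theta_v-\theta_u)(\cT\kappa_u,\cT\kappa_v)=(\cT\kappa_u,\cT\kappa_v)$. By the Schwarz inequality and the trivial bound,
\begin{equation*}
\big|\av{(\cT\kappa_u,\cT\kappa_v)}\big|\le Ca^2\min\{1,\cR(u,v)^{-1/2}\}.
\end{equation*}
Averaging over $u$ and $v$ gives $\av{|\cT\bar\kappa|^2}\le Ca^2\sqrt\gamma$. Also $\av{|\bar Q_1-\bar\kappa|}\le\av{|Y_u|^2}/a\le C/a$. Letting $n\to\infty$ and then $a\to\infty$, we see that $[H,\bar Q_1]\to0$ in probability. It remains to let $H$ run over a basis. $\blacksquare$

\medskip
Lemmas \ref{lem:order} and \ref{lem:MW} do not yet determine the limit law. For $p=\infty$, for instance, $\cM$ contains matrices of all signatures. The missing information comes from the random matrix side of \eqref{repr}.

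\begin{lemma}\label{lem:PD}
Take a limit law for the measure of Proposition \ref{pr1}. Let $\xi\in\R^m$ consist of the first $m$ diagonal entries of $Q$, and $\xi'\in\R^m$ of the last $m$. Then for all Borel sets $B,B'\subset\R^m$
\begin{equation}\label{PD}
\mathbf P\{\xi\in B,\,-\xi'\in B'\}^2\le\mathbf P\{\xi\in B,\,-\xi'\in B\}\;\mathbf P\{\xi\in B',\,-\xi'\in B'\}.
\end{equation}
\end{lemma}

\emph{Proof.} For $x,x'\in\R^m$ put $h(x)=\prod_{a=1}^m\det(x_a/n-M)$. This is a real random variable, and
\begin{equation*}
D_{2m}(\diag\{x,x'\})=\E\,h(x)h(x')/F_{2m}(0).
\end{equation*}
So the left side is a positive semidefinite kernel in $(x,x')$. By \eqref{repr}, so is its limit $\E\,e^{-ix\cdot\xi-ix'\cdot\xi'}$. Integrate the limit against $f(x)\overline{f(x')}$, where $f$ is a Schwartz function with Fourier transform $\varphi$. We obtain
\begin{equation*}
\E\,\varphi(\xi)\overline{\varphi(-\xi')}\ge0.
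\end{equation*}
By approximation in $L^2$ of the laws of $\xi$ and $-\xi'$, this holds for all bounded Borel $\varphi$. Inequality \eqref{PD} is the Schwarz inequality for this nonnegative form, applied to the indicators of $B$ and $B'$. $\blacksquare$

\begin{lemma}\label{lem:signature}
Take a limit law for the measure of Proposition \ref{pr1}. Suppose that $Q^2=r^2I$ almost surely, with a constant $r>0$. Then $Q$ has exactly $m$ positive eigenvalues almost surely, and $\E\,e^{-i\tr XQ}=\cS_{2m}(rX)$.
\end{lemma}

\emph{Proof.} By invariance, $Q=r(2P-I)$, where with some probability $a_k$ the matrix $P$ is a uniformly distributed orthogonal projection of rank $k$, $0\le k\le2m$. For $\varepsilon\in(0,1/2)$ apply \eqref{PD} to $B=\{\xi_1\ge r(1-2\varepsilon)\}$ and $B'=-B$. The two factors on the right are equal by invariance. Writing $q_1=P_{11}$ and $q_2=P_{m+1,m+1}$, we get
\begin{equation}\label{corner}
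\mathbf P\{q_1\ge1-\varepsilon,\ q_2\ge1-\varepsilon\}\le\mathbf P\{q_1\ge1-\varepsilon,\ q_2\le\varepsilon\}.
\end{equation}

Given the rank $k$, we can write $q_i=|\Pi v_i|^2$. Here $\Pi$ is the projection on a fixed $k$-dimensional subspace $E$, and $v_1,v_2$ are two columns of a Haar unitary matrix. Recall that the projection of a uniform unit vector on a proper subspace of complex dimension $l$ has squared norm at most $\varepsilon$ with probability of exact order $\varepsilon^l$. In particular, $\mathbf P\{q_1\ge1-\varepsilon\}\asymp\varepsilon^{2m-k}$ for $k\ge1$.

Given $v_1$, the vector $v_2$ is uniform on the unit sphere of $v_1^\perp$, and $E'=E\cap v_1^\perp$ has dimension at least $k-1$. If $q_2\le\varepsilon$, the projection of $v_2$ on $E'$ has squared norm at most $\varepsilon$. So $\mathbf P\{q_2\le\varepsilon\mid v_1\}\le C\varepsilon^{k-1}$ for $1\le k<2m$. The ranks $0$ and $2m$ do not contribute to the right side of \eqref{corner}, which is therefore at most $C\varepsilon^{2m-1}$.

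Now let $k>m$. Then $E'\ne\{0\}$, and its codimension in $v_1^\perp$ is at most $2m-k$. Hence $\mathbf P\{q_2\ge1-\varepsilon\mid v_1\}\ge C^{-1}\varepsilon^{2m-k}$, and the left side of \eqref{corner} is at least
\begin{equation*}
C^{-1}a_k\varepsilon^{2(2m-k)}\ge C^{-1}a_k\varepsilon^{2m-2}.
\end{equation*}
Letting $\varepsilon\to0$ gives $a_k=0$. Inequality \eqref{PD} also holds for $-Q$, so $a_k=0$ for $k<m$ as well. The last assertion is the first equality in \eqref{GUE}. $\blacksquare$

\medskip
We can now prove the theorem. It suffices to show that $\E\,e^{-i\tr XQ}$ has the required value for every limit law.

(i) Let $z_1,\ldots,z_{2m}$ be the eigenvalues of $Q_1$. For $p=\infty$,
\begin{equation*}
\Phi(Y)=\frac12\sum_{a}(z_a^2-\log z_a^2)+\frac12\sum_{l\ge2}\tr Q_l^2.
\end{equation*}
Since $\log y\le y-1$, with equality only at $y=1$, we have $\cM=\{Q_1^2=I,\ Q_l=0\text{ for }l\ge2\}$. By Lemma \ref{lem:order}, $Q^2=I$. Lemma \ref{lem:signature} completes the proof of (i).

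(ii) By Lemma \ref{lem:MW}, $Q=tI$ with a real random $t$. Apply \eqref{PD} to $B=\{\xi_1>0\}$ and $B'=-B$. The right side vanishes, and the left side is $\mathbf P\{t>0\}^2$. Exchanging $B$ and $B'$ gives $\mathbf P\{t<0\}=0$. Thus $Q=0$, which proves (ii).

Finally, let $\cL=-W^2\Delta$. Then $\hat\cL(k)\asymp W^2|k|^2$ for $k\in(-\pi,\pi]^d$, so $\Gamma\le C_d\,g_d(L)/(wW^2)$. For $v\ne0$, the Nash-Williams inequality for the boundaries of the cubes centred at $0$ gives
\begin{equation*}
wW^2\cR(0,v)\ge C_d^{-1}\sum_{j=1}^{|v|_\infty}j^{1-d}.
\end{equation*}
For fixed $\delta>0$, $|v|_\infty\ge\delta L$ and large $L$, the right side is at least $g_d(L)/C_{d,\delta}$. The remaining sites form a fraction $O(\delta)$ of $\T$. Hence $\gamma\to0$ if $wW^2/g_d(L)\to0$. $\blacksquare$

\section{Proof of Theorem \ref{th2}}\label{sec:th2}

Suppose first that $\gamma\to0$. Case (a) is contained in Theorem \ref{th1}(ii). In case (b), $Q$ is traceless and, by Lemma \ref{lem:MW}, a multiple of the identity. So $Q=0$ and $D_2\to1$.

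Now let $\Gamma\to0$. We need the set $\cM$; in case (a) the computation below is a special case of the saddle-point inequality of \cite{Af}. Put $y=t^2+\rho^2$ and $\sigma=|s|$, and recall that $\lambda=0$ in case (a) and $t=0$ in case (b). By \eqref{A2} and \eqref{Alambda}, in both cases
\begin{equation}\label{f}
\Phi(Y)\ge f(y,\sigma):=y+\frac{\sigma^2}2-\log(\lambda^2+y+b_2\sigma).
\end{equation}
For any $y,\sigma\ge0$, equality is attained by taking $t=0$ and $s=-\sigma$. Therefore $\cM$ consists of the points where equality holds in \eqref{f} and $(y,\sigma)$ minimizes $f$.

On the quadrant $y,\sigma\ge0$ the function $f$ is strictly convex where it is finite, and it tends to infinity at infinity. So it has a unique minimum point. If $y>0$ there, the first order conditions read
\begin{equation*}
\lambda^2+y+b_2\sigma=1,\qquad \sigma=b_2,
\end{equation*}
that is, $y=1-\lambda^2-2/p$. Conversely, if this number is positive, the point just found is stationary and hence is the minimum. Thus $t^2+\rho^2=r^2$ on $\cM$.

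By Lemma \ref{lem:order}, for $r=0$ every limit law is concentrated at $0$, and $D_2\to1$. Let $r>0$. In case (b), $Q$ is traceless with eigenvalues $\pm r$, and invariance gives $\E\,e^{-i\tr XQ}=\cS_2(rX)$. In case (a), equality in \eqref{f} means
\begin{equation*}
|t^2-\rho^2+b_2s|=t^2+\rho^2+b_2|s|,
\end{equation*}
which forces $t\rho=0$. So $Q^2=r^2I$, and Lemma \ref{lem:signature} gives the same answer. $\blacksquare$

\section{Proof of Theorem \ref{th3}}\label{sec:th3}

Since $p=\infty$, the fields $Q_l$ with $l\ge2$ are independent of $Q_1$. We discard them and write $Y_u=Q_{1,u}$. In this section the constants may also depend on $d$, $w$, $W$ and $\sum_\ell\varepsilon_\ell$, but not on $L$ or $c$. The operator $\cL_c$ is reflection positive, and $\cL_c\ge-W^2\Delta$.

Let $r_L$ be a median of $(\tr\bar Y^2/2m)^{1/2}$. On $\cM$ this quantity equals $1$. Lemma \ref{lem:order} holds for every sequence of ensembles, so there are $\Gamma_0$ and $n_0$, depending only on $m$ and $\delta$ once $d$ is fixed, such that $|r_L-1|\le\delta$ whenever $\Gamma\le\Gamma_0$ and $n\ge n_0$. For $d\ge3$ we have $\Gamma\le C_d/(wW^2)$ for all $L$ and $c$. We take $C_0=C_d/\Gamma_0$, and redefine $r_L=1$ for the finitely many $L$ with $n<n_0$.

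\begin{lemma}\label{lem:conc}
For almost every $c$, $\ \tr\bar Y^2-2mr_L^2\to0$ in probability as $L\to\infty$.
\end{lemma}

\emph{Proof.} We call a sequence of random variables $B_L$ \emph{concentrated} if $\av{|B_L-\av{B_L}|}\to0$. It is enough to show that $|\bar Y|^2=\tr\bar Y^2$ is concentrated. Put
\begin{equation*}
T_0=\frac1N(Y,-\Delta Y),\qquad T_\ell=\frac1N(Y,(I-G_\ell)Y)\quad(\ell\ge1),\qquad \varepsilon_0=W^2.
\end{equation*}
These variables are nonnegative, and $\av{T_\ell}\le C$ for all $\ell$ by Lemma \ref{lem:moment}. From \eqref{measure} and \eqref{Lc},
\begin{equation*}
\frac{\partial}{\partial c_\ell}\av{T_\ell}=-\frac{n\varepsilon_\ell}2\Var T_\ell,\qquad\text{so}\qquad \int\Var T_\ell\,dc\le\frac C{\varepsilon_\ell L^d}.
\end{equation*}
The last bound is summable in $L$. Hence, for almost every $c$, $\Var T_\ell\to0$ for all $\ell\ge0$. Fix such a $c$. Since $\sum_\ell\varepsilon_\ell<\infty$, the variable $N^{-1}(Y,\cL_cY)$ is concentrated.

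The measure \eqref{measure} is the Gaussian measure $\E_0$ on a space of dimension $4m^2N$, weighted by $\prod_u(\det Y_u)^w$. This weight is homogeneous of degree $2mn$. Passing to polar coordinates, we see that $w(Y,(I+\cL_c)Y)$ has the $\chi^2$ distribution with $4m^2N+2mn$ degrees of freedom. So $N^{-1}(Y,(I+\cL_c)Y)$ is concentrated, and therefore so is $N^{-1}\sum_u|Y_u|^2$.

For each $\ell\ge1$, with $\hat Y(k)=N^{-1/2}\sum_ue^{ik\cdot u}Y_u$,
\begin{equation*}
|\bar Y|^2=\frac1N\sum_u|Y_u|^2-T_\ell-\frac1N\sum_{k\ne0}\hat G_\ell(k)|\hat Y(k)|^2.
\end{equation*}
The first two terms on the right are concentrated. The last sum is nonnegative. By \eqref{IR}, for every $\eta\in(0,1)$ its expectation is at most
\begin{equation*}
\frac CN\sum_{k\ne0}\frac1{|k|^2(1+\ell^2|k|^2)}\le C\Big(\eta+\frac1{\ell^2\eta^2}\Big).
\end{equation*}
Here we have split the sum at $|k|=\eta$ and used $d\ge3$. Letting $L\to\infty$, then $\ell\to\infty$, and then $\eta\to0$, we conclude that $|\bar Y|^2$ is concentrated. $\blacksquare$

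\medskip
Fix $c$ as in the lemma. Take a subsequence along which $r_L\to r>0$ and $\bar Y$ has a limit law. Then $\tr Q^2=2mr^2$ almost surely. We claim that in fact $Q^2=r^2I$.

Apply \eqref{PD} to $B=\{|\xi|^2>mr^2\}$ and $B'=\R^m$. Since $|\xi|^2+|\xi'|^2\le\tr Q^2=2mr^2$, the vectors $\xi$ and $-\xi'$ cannot both lie in $B$. So the right side of \eqref{PD} vanishes, and $|\xi|^2\le mr^2$ almost surely.

By invariance, for almost every $Q$ the same bound holds for the diagonal of $UQU^*$ for almost every unitary $U$. By continuity it holds for every $U$. Hence the squares of any $m$ eigenvalues of $Q$ have sum at most $mr^2$. The squares of all $2m$ eigenvalues have sum $2mr^2$, so every such sum equals $mr^2$. Comparing two sets which differ in one eigenvalue, we find that all the squares are equal. This proves the claim.

By Lemma \ref{lem:signature} and \eqref{repr}, $D_{2m}(X)\to\cS_{2m}(rX)$ along the subsequence. Every subsequence contains a subsequence of this kind, and the theorem follows. $\blacksquare$

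\section{Appendix}

\subsection{Grassmann variables}

The variables $\bpsi_a,\psi_a$, $a=1,\ldots,k$, pairwise anticommute, and functions of them are defined by terminating power series. We normalize the integral $\int\cdot\,d\bpsi\,d\psi$ to be the coefficient of $\prod_a\bpsi_a\psi_a$. Then for every $k\times k$ matrix $B$
\begin{equation}\label{det}
\int\exp\bigg\{\sum_{a,b}B_{ab}\bpsi_a\psi_b\bigg\}\,d\bpsi\,d\psi=\det B.
\end{equation}
Let $z_q$ be complex linear combinations of centred jointly Gaussian variables, and let $\omega_q$ be even elements of the Grassmann algebra. The $\omega_q$ commute, so Wick's formula gives the Hubbard--Stratonovich identity
\begin{equation}\label{HS}
\E\exp\bigg\{\sum_qz_q\omega_q\bigg\}=\exp\bigg\{\frac12\sum_{q,q'}\E\{z_qz_{q'}\}\,\omega_q\omega_{q'}\bigg\}.
\end{equation}

\subsection{The infrared bound}\label{sec:IR}

\begin{proposition}[\cite{FSS,FILS}; see also \cite{Bi}]
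Let $L$ be even and let $\cL$ be reflection positive. Let $\varpi$ be a nonzero positive measure on a Euclidean space $\cH$ with $\int e^{\varepsilon|y|^2}\varpi(dy)<\infty$ for some $\varepsilon>0$. Consider the probability measure on $\cH^\T$ proportional to $\exp\{-\frac w2(Y,\cL Y)\}\prod_u\varpi(dY_u)$. Then for every unit vector $e\in\cH$ and every $k\ne0$
\begin{equation}\label{IR}
\av{\Big|N^{-1/2}\sum_ue^{ik\cdot u}(e,Y_u)\Big|^2}\le\frac1{w\hat\cL(k)}.
\end{equation}
\end{proposition}

The proposition is often stated for compactly supported $\varpi$; the form above follows by truncation at fixed $L$. We use it with $\varpi(dy)=e^{-w\Phi(y)}dy$.

Let us check the examples. For $-\Delta$ the matrix $\{K(u-\vartheta v)\}_{u,v\in\T_+}$ is diagonal with nonnegative entries. For $I-G_\ell$ we have $K(u-v)=(G_\ell)_{uv}$, and this matrix equals $\frac12(B_+^{-1}-B_-^{-1})$. Here $B_+$ and $B_-$ are the restrictions of $I-\ell^2\Delta$ to the $\vartheta$-even and the $\vartheta$-odd functions, viewed as operators on $\T_+$. The difference $B_--B_+$ is diagonal and nonnegative, so $B_+^{-1}\ge B_-^{-1}$. Finally, $(-\Delta)^{\alpha/2}$ is a positive multiple of $\int_0^\infty(I-G_\ell)\ell^{-1-\alpha}d\ell$ for $0<\alpha<2$.

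\subsection{Logarithms of Gaussian polynomials}\label{sec:CW}

Let $P\ne0$ be a real polynomial of degree at most $k$, $k\ge1$, and let $g$ be a standard Gaussian vector. The inequality of Carbery and Wright \cite{CW} states that
\begin{equation*}
\mathbf P\big\{|P(g)|\le\varepsilon\,(\E P(g)^2)^{1/2}\big\}\le Ck\,\varepsilon^{1/k},\qquad \varepsilon>0,
\end{equation*}
with an absolute constant $C$. Hence the variables $\log|P(g)|$ are uniformly integrable when $P$ ranges over a compact set of nonzero polynomials of degree at most $k$. It follows that $P\mapsto\E\log|P(g)|$ is finite and continuous on the set of such polynomials.

\end{document}
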